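\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\swapnumbers
\theoremstyle{definition}
\newtheorem{ttt}{}[section]
\newtheorem{nota}[ttt]{Notation}
\newtheorem{ex}[ttt]{Example}
\theoremstyle{plain}
\newtheorem{theo}[ttt]{Theorem}
\newtheorem{prop}[ttt]{Proposition}
\newtheorem{lem}[ttt]{Lemma}
\newtheorem{coro}[ttt]{Corollary}
\newtheorem{facs}[ttt]{Facts}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cores}{cores}
\newcommand{\bP}{\mathbf P}
\newcommand{\bA}{\mathbf A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
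\newcommand{\F}{\mathbb F}
\newcommand{\calD}{\mathscr D}
\newcommand{\calO}{\mathscr O}

\title{\textbf{On weak approximation for cubic surfaces\\ with azygetic double-sixes}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Elsenhans and Jahnel used Galois invariant double-sixes to compute the Brauer--Manin set of a smooth cubic surface $S$ with $\Br(S)/\Br(k)$ of even order. We ask whether this set is the closure of the rational points. When the order is four, we prove over every number field that it is, except in one explicit configuration of the local evaluation maps. In that configuration, at most one further parity condition can occur. As a consequence, the conjecture of Colliot-Th\'el\`ene and Sansuc holds for $100\%$ of the members of a family that contains all such surfaces with a rational point. We also prove it for a class of surfaces where the order is two.
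\end{abstract}

\section{Introduction}

\begin{ttt}
Let $S$ be a smooth cubic surface over a number field $k$. Colliot-Th\'el\`ene and Sansuc conjectured that $S(k)$ is dense in the Brauer--Manin set $S(\bA_k)^{\Br}$. This is known when $S$ contains a line over $k$, by work of Salberger and Skorobogatov \cite{SS}. Their method needs a conic bundle, and a surface of Picard rank one has none.

For an arbitrary $S$ with a rational point, Swinnerton-Dyer \cite{SD2} proved weak approximation away from finitely many places. He also determined the closure of $S(k)$ for particular surfaces, by searching for points. The difficulty in general is to show that rational points with prescribed local invariants exist at all.
\end{ttt}

\begin{ttt}
Elsenhans and Jahnel \cite{EJ} attach a Brauer class to each Galois invariant double-six. Their main theorem says that every element of order two in $\Br(S)/\Br(k)$ is of this kind. If the group has order four, its non-zero elements come from a triple of azygetic double-sixes. This determines $S(\bA_k)^{\Br}$, which is an upper bound for the closure of $S(k)$. We show that the same double-sixes also give a lower bound.

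Say that a class {\em works at\/} a place $v$ if its evaluation on $S(k_v)$ is not constant.
\end{ttt}

\begin{theo}\label{main}
Let $S$ be a smooth cubic surface over a number field $k$. Suppose that $S(\bA_k)\neq\emptyset$ and that $\Br(S)/\Br(k)$ has order four.
\begin{enumerate}
\item[\rm a)] $S(k)$ is dense in $S(\bA_k)^{\Br}$ as soon as one of the following holds.
\begin{enumerate}
\item[\rm i)] At some place, all three non-zero classes work.
\item[\rm ii)] One of the three classes works at every place at which any of them works.
\end{enumerate}
\item[\rm b)] If neither holds, the closure of $S(k)$ is either $S(\bA_k)^{\Br}$ or the subset defined by the single parity condition \eqref{parity} below.
\item[\rm c)] All the surfaces considered belong to the explicit family \ref{family}. Condition {\rm i)} holds for $100\%$ of the integral parameters of this family.
\end{enumerate}
\end{theo}

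\begin{theo}\label{main2}
Let $S$ be a smooth cubic surface over a number field $k$ with a triple $\calD_1,\calD_2,\calD_3$ of azygetic double-sixes. Suppose that $\calD_1$ is Galois invariant, and that $\calD_2$ and $\calD_3$ are defined over a quadratic extension $L$ and are conjugate. Let $K$ be the field of definition of the two sixers of $\calD_1$. If all decomposition groups of $KL/k$ are cyclic, then $S(k)$ is dense in $S(\bA_k)^{\Br}$.
\end{theo}

\begin{ttt}
The hypothesis of Theorem \ref{main2} concerns only the Galois operation on the lines. It holds, for example, if $k=\Q$ and $KL=\Q(\sqrt{13},\sqrt{17})$. For the largest Galois groups allowed in the two theorems, the orbit structures on the lines are $[6,6,6,9]$ and $[6,9,12]$, and the Picard rank is one.

The full conjecture for surfaces with an invariant double-six is not reached. We cannot exclude the second alternative in \ref{main}.b). For the orbit structure $[12,15]$, we obtain only the reduction in Theorem \ref{one}.
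\end{ttt}

\begin{ttt}
The Brauer class of a double-six is represented by a smooth conic bundle over $S$. We show that its total space is birational over $k$ to a cubic threefold containing a line, so that the fibration method applies to it. A triple of azygetic double-sixes gives three such threefolds. On each, one class becomes constant while the others survive. Each therefore supplies rational points with new local invariants, and we combine these points by drawing chords.

Several ingredients are borrowed. Over an algebraically closed field, the threefold is the six-nodal determinantal cubic of C.~Segre. Its relation to the cubic surface and the description of its lines are in Hassett and Tschinkel \cite{HT}. Fibring a cubic hypersurface by the hyperplanes through a line is Harari's idea \cite{Ha}. The chord construction is used as in Manin \cite{Ma} and Swinnerton-Dyer \cite{SD2}.
\end{ttt}

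\section{Brauer classes and chords -- Generalities}

\begin{ttt}
Throughout, $S$ is a smooth cubic surface over a number field $k$, and $H$ is the hyperplane class. A {\em root\/} is a class $\rho\in\Pic(S_{\bar k})$ with $\rho\cdot H=0$ and $\rho^2=-2$. We recall some classical facts \cite[Chapter 9]{Do}.

Double-sixes correspond to pairs $\pm\rho$ of roots. The systems $|H-\rho|$ and $|H+\rho|$ map $S_{\bar k}$ to $\bP^2$ and contract the two sixers $E_1,\dots,E_6$ and $G_1,\dots,G_6$. Here $E_i$ meets $G_j$ if and only if $i\neq j$. With $\ell:=H-\rho$, the roots having intersection number $\pm1$ with $\rho$ are the $\pm(\ell-E_a-E_b-E_c)$. Three double-sixes form an azygetic triple when their roots can be chosen with $\rho_1+\rho_2+\rho_3=0$. Then $\rho_i\cdot\rho_j=1$ for $i\neq j$.

The {\em field\/} of a Galois invariant double-six is the field of definition $K$ of $\rho$. One has $[K:k]\le2$. If $K\neq k$, we write $K=k(\sqrt D)$ and denote the conjugation by $\sigma$.
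\end{ttt}

\begin{lem}[well known]\label{hasse}
Suppose that $S$ has an invariant double-six with field $K$ and an adelic point. Then $S_K$ is $K$-rational, $S(k)$ is Zariski dense, and $\Br(S)/\Br(k)$ is killed by $2$.
\end{lem}

\begin{proof}
Contracting a sixer over $K$ gives a Severi--Brauer surface with an adelic point, which is $\bP^2_K$. The line through a general $K$-point and its conjugate meets $S$ in a $k$-point. Hence $S$ is unirational \cite{Ko}. The last assertion follows by restriction and corestriction.
\end{proof}

\begin{ttt}\label{class}
From now on, assume $S(k)\neq\emptyset$. Then Galois invariant divisor classes come from divisors. Let $\calD$ be an invariant double-six with field $K\neq k$, and let $R$ be a divisor on $S_K$ of class $\rho$. There is $\varphi\in k(S)^*$ with $\dv\varphi=R+\sigma R$. The quaternion algebra $(D,\varphi)$ is unramified on $S$ and defines
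\[
\cl(\calD)\in\Br(S)/\Br(k).
\]
This is the image of $\rho$ under the standard injection
\[
\widehat H^{-1}(\Gal(K/k),\Pic S_K)\hookrightarrow\Br(S)/\Br(k).
\]
In particular, it vanishes if and only if $\rho\in(\sigma-1)\Pic S_K$. For $K=k$, we put $\cl(\calD):=0$.

This is the class of \cite{EJ}. Indeed, let $E$, $G$, $F$ be the sums of the two sixers and of the other $15$ lines. The function used there has as its divisor the norm of $3E+2G-2F$, whose class is $-3\rho$.
\end{ttt}

\begin{lem}\label{triple}
Let $\calD_1,\calD_2,\calD_3$ be an azygetic triple, each member being Galois invariant. Then they have the same field $K$, and their classes add up to zero. If $K\neq k$, all three classes are non-zero.
\end{lem}

\begin{proof}
A Galois element multiplies each $\rho_i$ by a sign. The signs agree because $\rho_1+\rho_2+\rho_3=0$. This relation also gives the second assertion. Finally, $\rho_2\cdot(\sigma-1)N=-2\rho_2\cdot N$ is even for every $N$, while $\rho_2\cdot\rho_1=1$. Thus $\cl(\calD_1)\neq0$, and the others are treated alike.
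\end{proof}

\begin{facs}\label{facts}
Say that a smooth projective geometrically integral variety $Z$ over $k$ satisfies {\rm (BM)} if $Z(k)$ is dense in $Z(\bA_k)^{\Br}$. For geometrically rationally connected varieties, this is a birational invariant. We use the following results.
\begin{enumerate}
\item[\rm i)] {\rm\cite{SD1}} If $\Br(S)/\Br(k)$ has even order, it is $\Z/2\Z$ or $(\Z/2\Z)^2$.
\item[\rm ii)] {\rm\cite[5.5 and 5.11]{EJ}} If it has order four, its non-zero elements are the classes of an azygetic triple of invariant double-sixes.
\item[\rm iii)] {\rm\cite{SS}} A del Pezzo surface of degree four with a rational point satisfies {\rm (BM)}. Hence so does a smooth cubic surface containing a line over $k$.
\item[\rm iv)] {\rm\cite[\S4]{Ha}} Let $Z\to\bP^1$ be a morphism with a section whose generic fibre is geometrically integral and geometrically rational. If all but finitely many fibres over $\bP^1(k)$ satisfy {\rm (BM)}, then so does $Z$.
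\end{enumerate}
\end{facs}

\noindent
In \cite{EJ}, the ground field is $\Q$. But ii) is a statement on the subgroups of $W(E_6)$, so it holds over every number field.

\begin{nota}\label{ev}
Suppose that $S$ has an invariant double-six. Choose $P_0\in S(k)$ and a $k$-line tangent to $S$ at $P_0$ and not contained in $S$. It cuts out a cycle $2P_0+O$. Put
\[
B:=\{\beta\in\Br(S)\mid\beta(O)=0\}\cong\Br(S)/\Br(k),\qquad B^\vee:=\Hom(B,\Q/\Z).
\]
Then $2B=0$. We regard the classes $\cl(\calD)$ as elements of $B$. The maps
\[
\ev_v\colon S(k_v)\to B^\vee,\qquad x\mapsto(\beta\mapsto\inv_v\beta(x)),
\]
are locally constant, and zero for almost all $v$. Let $A_v$ be the image of $\ev_v$. We get a locally constant surjection $\ev\colon S(\bA_k)\to\bigoplus_vA_v$. The Brauer--Manin set is the preimage of
\[
\textstyle A^0:=\{(a_v)_v\in\bigoplus_vA_v\mid\sum_va_v=0\}.
\]
\end{nota}

\begin{lem}\label{chord}
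Over any extension of $k$, each $\beta\in B$ vanishes on the zero-cycle cut out by a line not contained in $S$. The sets $A_v\subseteq B^\vee$ and $\ev(S(k))\subseteq A^0$ are subgroups.
\end{lem}

\begin{proof}
Such a cycle is rationally equivalent to $2P_0+O$, on which $\beta$ vanishes.

Now let $x,y$ be points over $k$ or over $k_v$. We need a point $z$ over the same field with $\beta(z)=\beta(x)+\beta(y)$ for all $\beta\in B$. If $x=y$, or if the line $xy$ lies on $S$, then $\beta(x)=\beta(y)$ and we take $z=O$. Otherwise, we take the third point of intersection of that line with $S$.
\end{proof}

\section{One double-six -- A cubic threefold}

\begin{ttt}
Let $\calD$ be an invariant double-six with field $K\neq k$. For a matrix over $K$, put $M^*:=\sigma(M)^t$. The Hermitian $3\times3$ matrices form a $k$-vector space $\Herm$ of dimension nine, with the non-degenerate pairing $\tr(xw)$. We identify $\Herm\otimes\bar k$ with $M_3(\bar k)$. Galois elements that are non-trivial on $K$ then act with an additional transposition.

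Over the real numbers, the next lemma is contained in \cite{BK}.
\end{ttt}

\begin{lem}\label{herm}
There is a subspace $V\subset\Herm$ of dimension four such that
\[
S\cong\{x\in\bP(V)\mid\det x=0\}.
\]
Every point of $S$ has rank two. The left and the right kernel define the morphisms given by $|H-\rho|$ and $|H+\rho|$.
\end{lem}

\begin{proof}
The sheaf $\calO_{S_K}(H-\rho)$ has a minimal resolution on $\bP^3_K$ given by a matrix $M\colon\calO(-1)^3\to\calO^3$ whose determinant defines $S$. The cokernel of $M^t$ is $\calO_{S_K}(H+\rho)$. See \cite[4.1 and 9.3]{Do}. Hence $M$ and $M^*$ have isomorphic cokernels, and $M^*=PMQ$ with $P,Q\in\mathrm{GL}_3(K)$.

After replacing $M$ by $M(P^*)^{-1}$, we may assume $P=1$. Then $M=Q^*MQ$. The cokernel has only scalar endomorphisms, so $Q$ is a scalar of norm one. By Hilbert's Theorem 90, a scalar multiple of $M$ is Hermitian. Finally, a point at which $M$ has rank at most one would be singular on $S$.
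\end{proof}

\begin{nota}
For non-zero column vectors $a,b\in\bar k^3$, put
\[
T_{a,b}:=\{ab'^{\,t}+a'b^t\mid a',b'\in\bar k^3\}.
\]
This is the tangent space at $ab^t$ to the cone of matrices of rank one. It has dimension five and consists of singular matrices. Its orthogonal complement is
\[
T_{a,b}^\perp=\{w\mid wa=0,\ b^tw=0\}.
\]
We regard $(a,b)$ as a geometric point of the Weil restriction $R_{K/k}\bP^2$. Put $W:=V^\perp$, which has dimension five. We obtain two varieties over $k$,
\begin{align*}
X&:=\{(x,(a,b))\in S\times R_{K/k}\bP^2\mid x\in T_{a,b}\},\\
Y&:=\{w\in\bP(W)\mid\det w=0\}.
\end{align*}
\end{nota}

\begin{lem}\label{conic}
$X\to S$ is a smooth conic bundle whose class in $\Br(S)$ is $\cl(\calD)$ up to a constant. The map $\Br(S)\to\Br(X)$ is surjective.
\end{lem}

\begin{proof}
The fibre over $x=\mathrm{diag}(c_1,c_2,0)$ is given by
\[
a_3=b_3=0,\qquad c_2a_1b_1+c_1a_2b_2=0.
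\]
This is a smooth conic. Since $\mathrm{GL}_3\times\mathrm{GL}_3$ is transitive on the matrices of rank two, $X\to S$ is a smooth conic bundle.

Diagonalize the generic point of $S$ as a Hermitian matrix. The equation shows that the generic fibre has class $(D,-c_1c_2)$. Up to norms, $c_1c_2$ equals $m/x_0^2$, for $m$ a principal $2\times2$ minor and $x_0$ a linear form on $V$. On $S_K$, one has $\adj x=pq^t$, where $p$ and $q$ span the two kernels. Thus $m$ cuts out $R+\sigma R$ with $R\in|H+\rho|$. By \ref{class}, the class is $\cl(\calD)$ up to a constant.

Every Brauer class on a conic comes from the ground field. So each element of $\Br(X)$ comes from $\Br(k(S))$. A preimage has no residues on $S$, as all fibres are geometrically integral.
\end{proof}

\begin{prop}\label{threefold}
$Y$ is a cubic threefold with isolated singularities. It contains a $k$-line in its smooth locus and is $k$-birational to $X$. The variety $X$ has a rational point and satisfies {\rm (BM)}.
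\end{prop}

\begin{proof}
{\em First step.} The singularities.

The differential of the determinant at $w$ is the pairing with $\adj w$. If $w\in Y$ has rank two, then $\adj w$ has rank one and does not lie in $V_{\bar k}=W_{\bar k}^\perp$. Hence $Y$ is a smooth hypersurface at $w$.

Let $w=pq^t\in Y$ have rank one. A non-zero $x\in V_{\bar k}\cap T_{p,q}^\perp$ would be a point of $S$ with $\adj x$ proportional to $w\in V_{\bar k}^\perp$. That is a singular point of $S$. So the intersection is zero, which means $W_{\bar k}+T_{p,q}=M_3(\bar k)$.

Thus $\bP(W)$ meets the fourfold of rank one matrices transversally, in finitely many points $p_iq_i^t$. It follows that $Y$ is a cubic threefold with isolated singularities. In particular, it is geometrically integral.

\smallskip\noindent
{\em Second step.} A line.

The points $x\in S$ with $xp_i=0$ form a linear space contained in $S$, and so do those with $q_i^tx=0$. By Lemma \ref{hasse}, there is $x\in S(k)$ outside all of these spaces. Let $p$ and $q$ span its right and left kernel.

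Both $W_{\bar k}$ and $T_{p,q}$ lie in $x^\perp$, which has dimension eight. Their intersection is defined over $k$ and has dimension at least two. It yields a $k$-line $\Lambda\subset Y$. The matrices of rank one in $T_{p,q}$ have the form $pq'^{\,t}$ or $p'q^t$. By the choice of $x$, none of the $p_iq_i^t$ is among them. So $\Lambda$ lies in the smooth locus.

\smallskip\noindent
{\em Third step.} The birational map.

Let $X^\circ\subset X$ be the open set over the complement of the $27$ lines. For $(x,(a,b))\in X^\circ$, the linear space $\bP(V_{\bar k}\cap T_{a,b})$ is contained in $S$ and contains $x$. Hence it is the point $x$. In particular, $(a,b)$ determines $x$. Moreover,
\[
W_{\bar k}\cap T_{a,b}^\perp=(V_{\bar k}+T_{a,b})^\perp
\]
has dimension $9-(4+5-1)=1$. Its generator $w$ is a singular matrix. This defines a morphism $X^\circ\to Y$ over $k$.

The pairs $(a,b)$ annihilated by a given matrix of rank one form a surface, whereas $\dim X=3$. So $w$ has rank two on a dense open set. There, $w$ determines $(a,b)$ and hence $x$. The morphism is generically injective between geometrically integral threefolds. Therefore it is birational.

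\smallskip\noindent
{\em Fourth step.} Fibration.

The hyperplanes containing $\Lambda$ form a projective plane. Those which contain a singular point of $Y$, or are tangent to $Y$ at a point of $\Lambda$, form a subset of dimension at most one. By Bertini's theorem, a general one therefore cuts out a smooth cubic surface.

Take a pencil over $k$ of hyperplanes through $\Lambda$ that contains such a member. It gives a smooth projective model $Z\to\bP^1$ of $Y$. The generic fibre, and almost all fibres over $\bP^1(k)$, are smooth cubic surfaces containing $\Lambda$. A point of $\Lambda(k)$ gives a section. By Facts \ref{facts}.iii) and iv), $Z$ satisfies (BM), and hence so does $X$. Finally, $X(k)\neq\emptyset$ by the Lang--Nishimura lemma.
\end{proof}

\begin{theo}\label{one}
Let $\alpha\in B$ be the class of a Galois invariant double-six, and let $(x_v)\in S(\bA_k)^{\Br}$. Suppose there is $Q\in S(k)$ with $\inv_v\alpha(x_v)=\inv_v\alpha(Q)$ for every $v$. Then $(x_v)$ lies in the closure of $S(k)$.
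\end{theo}

\begin{proof}
If the field of the double-six is $k$, then $S$ is rational and there is nothing to prove. Otherwise, let $P\in S(k)$ be the image of a point of $X(k)$. By Lemma \ref{conic}, the conic bundle $X\to S$ has class $\alpha-\alpha(P)$.

By Lemma \ref{chord}, there is $N\in S(k)$ with $\ev(N)=\ev(P)+\ev(Q)$. Let $U\subset S$ be the dense open set of the points $x\neq N$ such that the line $Nx$ meets $S$ in three distinct points. Sending $x$ to the third point is an involution $\iota$ of $U$. Moving each $x_v$ slightly, we may assume $x_v\in U(k_v)$ without changing $\ev_v(x_v)$.

Put $y_v:=\iota(x_v)$. Then $\ev_v(y_v)=\ev_v(x_v)+\ev_v(N)$. So $(y_v)$ lies in $S(\bA_k)^{\Br}$, and $\alpha-\alpha(P)$ vanishes at every $y_v$. Hence $(y_v)$ lifts to $X(\bA_k)$. The lift is orthogonal to $\Br(X)$ by Lemma \ref{conic}. By Proposition \ref{threefold}, it is a limit of rational points. Projecting these to $S$ and applying $\iota$ gives the assertion.
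\end{proof}

\section{Three invariant azygetic double-sixes}

\begin{nota}
Let $B$ have order four, with non-zero elements $\alpha_1,\alpha_2,\alpha_3$. Let $\varepsilon_i$ be the non-zero element of $B^\vee$ that vanishes on $\alpha_i$. Then $\varepsilon_1+\varepsilon_2+\varepsilon_3=0$. Put
\[
\Sigma_i:=\{v\mid\varepsilon_i\in A_v\}.
\]
We call $S$ {\em exceptional\/} if the finite sets $\Sigma_1,\Sigma_2,\Sigma_3$ are non-empty and pairwise disjoint.
\end{nota}

\begin{theo}\label{four}
If $S$ is not exceptional, then $S(k)$ is dense in $S(\bA_k)^{\Br}$. If $S$ is exceptional, then the closure of $S(k)$ is either $S(\bA_k)^{\Br}$ or its subset given by
\begin{equation}\label{parity}
\sum_{v\in\Sigma_1}\inv_v\alpha_2(x_v)=0.
\end{equation}
\end{theo}

\begin{proof}
{\em First step.} Reduction to a finite group.

By Fact \ref{facts}.ii), Theorem \ref{one} applies to each $\alpha_i$. In particular, the closure of $S(k)$ is the full preimage under $\ev$ of the subgroup $\Gamma:=\ev(S(k))$ of $A^0$.

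\smallskip\noindent
{\em Second step.} Elements of $\Gamma$.

For $v\in\Sigma_i$, let $\varepsilon_i[v]\in\bigoplus_uA_u$ have entry $\varepsilon_i$ at $v$ and zero elsewhere. Let $v,v'\in\Sigma_i$. Choose an adelic point with image $\varepsilon_i[v]+\varepsilon_i[v']$. It lies in the Brauer--Manin set, and $\alpha_i$ vanishes at each of its components. Theorem \ref{one}, for $\alpha_i$ and $Q=O$, shows that it lies in the closure of $S(k)$. Hence
\[
\varepsilon_i[v]+\varepsilon_i[v']\in\Gamma\qquad(v,v'\in\Sigma_i,\ i=1,2,3).
\]
Let $\Gamma'\subseteq\Gamma$ be the subgroup generated by these elements.

\smallskip\noindent
{\em Third step.} The quotient $A^0/\Gamma'$.

For $a\in A^0$, let $n_i$ be the number of places with $a_v=\varepsilon_i$. Since $\sum n_i\varepsilon_i=0$, the three numbers have the same parity. If they are even, then $a\in\Gamma'$. If they are odd, then all $\Sigma_i$ are non-empty and
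\[
a\equiv\varepsilon_1[v_1]+\varepsilon_2[v_2]+\varepsilon_3[v_3]\pmod{\Gamma'}
\]
for any choice of $v_i\in\Sigma_i$.

A place that lies in two of the $\Sigma_i$ lies in all three, because $A_v$ is a group. Taking it for $v_1$, $v_2$ and $v_3$ gives $a\in\Gamma'$. So $\Gamma'=A^0$ unless $S$ is exceptional. If $S$ is exceptional, then $\Gamma'$ is the subgroup of index two on which $n_1$ is even. This is condition \eqref{parity}.
\end{proof}

\begin{ttt}
This proves parts a) and b) of Theorem \ref{main}. Indeed, condition i) says that some $A_v$ equals $B^\vee$. Condition ii) says that, for some $i$, no $A_v$ equals $\langle\varepsilon_i\rangle$. Both fail precisely when $S$ is exceptional.
\end{ttt}

\section{The case of two conjugate double-sixes}

\begin{theo}\label{conj}
Let $S$, $\calD_i$ and $L$ be as in Theorem \ref{main2}, with no assumption on decomposition groups. Suppose $S(k)\neq\emptyset$ and put $\alpha:=\cl(\calD_1)$. Assume that, whenever $\alpha$ works at a place $v$ that does not split in $L$, it also works on $S_L$ at the place above $v$. Then $S(k)$ is dense in $S(\bA_k)^{\Br}$.
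\end{theo}

\begin{proof}
{\em First step.} Reduction to two places.

At a point of the Brauer--Manin set, $\alpha$ has non-zero invariant at an even number of places, and it works at each of them. Let $v\neq v'$ be two places at which $\alpha$ works. By Lemma \ref{chord} and Theorem \ref{one}, it suffices to find $N\in S(k)$ such that $\alpha(N)$ is ramified exactly at $v$ and $v'$.

\smallskip\noindent
{\em Second step.} A point over $L$.

Over $L$, all three double-sixes are invariant. Normalize their classes $\alpha_1,\alpha_2,\alpha_3$ at $O$. Then $\alpha_1$ is the restriction of $\alpha$, and $\alpha_1=\alpha_2+\alpha_3$. The conjugation $\tau$ of $L/k$ interchanges $\alpha_2$ and $\alpha_3$.

There are a place $w\mid v$ and a point $x_w\in S(L_w)$ with $\alpha_1(x_w)\neq0$. This is clear if $v$ splits, and it is our assumption otherwise. In particular, $\alpha_1\neq0$. By Lemma \ref{triple} and Fact \ref{facts}.i), the $\alpha_i$ are all the non-zero elements of $\Br(S_L)/\Br(L)$.

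Exactly one of $\alpha_2,\alpha_3$ vanishes at $x_w$. Applying $\tau$ to $w$ and $x_w$ if necessary, we may assume that it is $\alpha_2$. Choose $w'\mid v'$ and $x_{w'}$ in the same way, and take $O$ at all other places of $L$. This adelic point lies in the Brauer--Manin set of $S_L$, and $\alpha_2$ vanishes at all its components. Apply Theorem \ref{one} to $S_L$ and $\calD_2$. We obtain $Q\in S(L)$ such that $\alpha_1(Q)$ is ramified exactly at $w$ and $w'$.

\smallskip\noindent
{\em Third step.} Descent.

The class $\cores_{L/k}\alpha_1(Q)$ is ramified exactly at $v$ and $v'$. If $Q$ were $k$-rational, or lay on a $k$-line in $S$, then $\alpha_1(Q)$ would come from $\Br(k)[2]$, and its corestriction would vanish. So the line through $Q$ and $\tau Q$ meets $S$ in a third point $N\in S(k)$. Lemma \ref{chord} gives $\alpha(N)=\cores_{L/k}\alpha_1(Q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
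We may assume that $S$ has an adelic point, hence a rational one. Let $v$ be a place that does not split in $L$, and let $w\mid v$. By Theorem \ref{conj}, it is enough to show that $\alpha$ does not work at $v$. This is clear if $K$ embeds into $k_v$.

Otherwise, $K\otimes k_v=L_w$, as the decomposition group is cyclic. Then $\rho_1,\rho_2,\rho_3$ are all defined over $L_w$. The conjugation $\sigma$ sends $\rho_1$ to $-\rho_1$ and interchanges $\pm\rho_2$ with $\pm\rho_3$. Hence $\sigma\rho_2=-\rho_3$, that is, $\rho_1=(\sigma-1)\rho_2$. By \ref{class}, $\alpha$ becomes constant over $k_v$.
\end{proof}

\section{A local criterion}

\begin{ttt}
We now give a sufficient condition for \ref{main}.a.i). The argument follows the pattern of the computation for classes of order three at primes of conical reduction in \cite{CKS}.
\end{ttt}

\begin{prop}\label{local}
Let $B$ have order four, and let $K=k(\sqrt D)$ be the field of the three double-sixes. Let $v\nmid2$ be a finite place with $v(D)=1$, and let $\calO$ be the valuation ring of $k_v(\sqrt D)$. Suppose that the equation of $S$ over $k_v$ is
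\[
\Phi(x_0,x_1,x_2,\sqrt D\,x_3)=0,
\]
for a cubic form $\Phi\in\calO[x_0,x_1,x_2,y]$ with smooth reduction. Then all three non-zero classes work at $v$.
\end{prop}

\begin{proof}
Let $\F$ be the residue field. Since $\Phi(x_0,x_1,x_2,\sqrt Dx_3)$ has coefficients in $k_v$, the reduction $\bar\Phi$ is even in $y$. A singular point of the plane section $\bar C\colon y=0$ would thus be singular on the surface $\bar\Phi=0$. So the plane section $C\colon x_3=0$ of $S_{k_v}$ has the smooth reduction $\bar C$.

Let $\rho$ be the root of one of the three double-sixes. It specializes to a root $\bar\rho$ on $\bar\Phi=0$. For a root, $h^0$, $h^2$ and the Euler characteristic vanish, and hence so does $h^1$. Therefore $h^0(\bar\rho)=0$ and $h^1(\bar\rho-\bar C)=h^1(-\bar\rho)=0$. It follows that $\bar\rho|_{\bar C}$ has no sections and is non-trivial.

Up to a constant, the Brauer class restricts on $C$ to $(D,\varphi)$, where $\dv\varphi=R+\sigma R$ and $R$ has class $\rho|_C$. Scale $\varphi$ to be a unit at the generic point of $\bar C$. As $\sigma$ acts trivially on $\bar C$, we get $\dv\bar\varphi=2\bar R$, with $\bar R$ not principal. Thus $\sqrt{\bar\varphi}$ defines a geometrically connected \'etale double cover $\bar C'\to\bar C$.

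Let $x\in C(k_v)$ have reduction $\bar x$. We may move $R$ away from $\bar x$ by a function that is a unit at the generic point of $\bar C$. This changes $\varphi$ by a norm and $\bar\varphi$ by a square. Then $\varphi(x)$ is a unit, and $(D,\varphi(x))$ splits if and only if $\bar x$ lifts to $\bar C'(\F)$.

The curves $\bar C'$ and $\bar C$ have genus one and isogenous Jacobians. So they have the same, positive, number of $\F$-points. Hence exactly half of the points of $\bar C(\F)$ lift. By Hensel's lemma, the class takes both values on $C(k_v)$.
\end{proof}

\section{Application: Almost all surfaces with a Brauer group of order four}

\begin{ttt}\label{family}
Consider the following data, where $K:=k[\delta]/(\delta^2-D)$ and $\sigma\delta=-\delta$.
\begin{itemize}
\item An element $D\in k$.
\item A monic cubic polynomial $f\in K[T]$.
\item A polynomial $g=\sum_{r,s=0}^2g_{rs}T^rT'^s$ over $K$ with $\sigma g_{rs}=g_{sr}$.
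\end{itemize}
In the basis $1,\delta$, they form a point $\mathbf p\in k^{16}$. Put
\[
b_x(T,T'):=x_0+x_1(T+T')+x_2TT'+\delta x_3(T-T').
\]
Let $M(x)$ be the $3\times3$ coefficient matrix of the remainder of $gb_x$ modulo $f(T)$ and $(\sigma f)(T')$. It is Hermitian. Define $S_{\mathbf p}\subset\bP^3_k$ by $\det M(x)=0$. Call $\mathbf p$ {\em admissible\/} if $D$ is not a square, $f$ is separable, and $S_{\mathbf p}$ is a smooth surface.

Let $t_i$ and $t'_j$ be the zeroes of $f$ and $\sigma f$, and let $u(t)$ be the column vector with entries $1,t,t^2$. Then
\begin{equation}\label{values}
u(t_i)^t\,M(x)\,u(t'_j)=g(t_i,t'_j)\,b_x(t_i,t'_j).
\end{equation}
\end{ttt}

\begin{prop}\label{versal}
Up to isomorphism, the $S_{\mathbf p}$ with $\mathbf p$ admissible are exactly the smooth cubic surfaces over $k$ that have a rational point and for which $\Br(S)/\Br(k)$ has order four.
\end{prop}

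\begin{proof}
Let $\mathbf p$ be admissible. The two kernels of $M$ contract the sixers of a double-six with field $K$. So $S_{\mathbf p}$ is rational over $K$ and has a $k$-point.

By \eqref{values}, the three lines $b_x(t_i,\cdot)=0$ belong to one sixer, and the three lines $b_x(\cdot,t'_j)=0$ belong to the other. They lie in opposite rulings of the quadric on which $b_x$ factors. So we may number them $E_1,E_2,E_3$ and $G_4,G_5,G_6$. The Galois group preserves or interchanges the two triples, according to its operation on $K$. Since
\[
(H+\rho)-G_4-G_5-G_6=-(\ell-E_1-E_2-E_3),
\]
the root $\ell-E_1-E_2-E_3$ is invariant up to sign. Together with $\rho$, it gives an azygetic triple of invariant double-sixes. Lemma \ref{triple} and Fact \ref{facts}.i) show that the order is four.

Conversely, let $S$ be given. Choose a triple as in Fact \ref{facts}.ii), and a Hermitian matrix $M$ for $\calD_1$ as in Lemma \ref{herm}. Number the lines so that $\rho_2=\pm(\ell-E_1-E_2-E_3)$. The lines of $\calD_1$ not orthogonal to $\rho_2$ are $E_1,E_2,E_3,G_4,G_5,G_6$. They lie on a smooth quadric over $k$ whose rulings are conjugate over $K$.

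The base of the first ruling is a conic over $K$ with a divisor of degree three. So it is $\bP^1_K$, and the quadric is $R_{K/k}\bP^1$. Hence there are coordinates on $\bP^3_k$ and a separable $f$ such that the six lines are $b_x(t_i,\cdot)=0$ and $b_x(\cdot,t'_j)=0$.

The left kernels of $M$ along $E_1,E_2,E_3$ are three non-collinear points, permuted by $\Gal(\bar k/K)$ like the $t_i$. After replacing $M$ by $PMP^*$ with $P\in\mathrm{GL}_3(K)$, they are the $u(t_i)$. The linear form $u(t_i)^tM(x)u(t'_j)$ then vanishes on two lines that span the plane $b_x(t_i,t'_j)=0$. So it is a multiple of $b_x(t_i,t'_j)$. Interpolation gives a unique $g$ satisfying \eqref{values}. By uniqueness, $g$ is defined over $K$ and Hermitian.
\end{proof}

\begin{coro}
Let $\calO_k$ be the ring of integers of $k$. The set of all $\mathbf p\in\calO_k^{16}$ such that $\mathbf p$ is admissible and $S_{\mathbf p}$ satisfies condition {\rm i)} of Theorem \ref{main} has natural density one. For these $\mathbf p$, the set $S_{\mathbf p}(k)$ is dense in $S_{\mathbf p}(\bA_k)^{\Br}$.
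\end{coro}

\begin{proof}
Let $\Phi$ be the determinant formed with $y$ in place of $\delta x_3$, and set $\delta=0$ in its coefficients. Consider the condition that this form be smooth and that $f|_{\delta=0}$ be separable. It is an open condition on the $15$ parameters other than $D$. We claim that it is non-empty over $\bar k$.

For $\delta=0$, we may take $t'_i=t_i$, and the $g(t_i,t_j)$ form an arbitrary symmetric matrix. The matrices with entries $b_x(t_i,t_j)/(f'(t_i)f'(t_j))$ are exactly those whose rows and columns sum to zero. For a suitable $g$, and in suitable coordinates, \eqref{values} therefore becomes
\[
\begin{pmatrix}
3(u_2+u_3)&u_3+y&u_2-y\\
u_3-y&3(u_1+u_3)&u_1+y\\
u_2+y&u_1-y&3(u_1+u_2)
\end{pmatrix}.
\]
The determinant is $8(3s_1s_2-2s_3+y^2s_1)$, where the $s_i$ are the elementary symmetric functions of $u_1,u_2,u_3$. The plane cubic $s_1s_2=\lambda s_3$ is smooth for $\lambda\neq0,1,9$, and the line $s_1=0$ meets it in three distinct points. Hence the surface is smooth, which proves the claim.

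Now let $v\nmid2$ be a finite place of norm $q_v$. Suppose that $v(D)=1$ and that the open condition holds modulo $v$. Then $\mathbf p$ is admissible, and Proposition \ref{local} applies. These are congruence conditions modulo the square of the prime, of density $d_v=q_v^{-1}+O(q_v^{-2})$.

By the Chinese remainder theorem, the parameters that fail them at every $v$ have upper density at most $\prod_{q_v\le n}(1-d_v)$, for every $n$. This product tends to zero, since $\sum_vq_v^{-1}$ diverges. Together with Proposition \ref{versal}, this proves Theorem \ref{main}.c).
\end{proof}

\begin{ex}
The last example of \cite{EJ} is the surface
\begin{multline*}
-2x^3+3x^2z+9x^2w-4xy^2-8xyz-10xzw+4xw^2-4y^3-3y^2z\\
-4y^2w-2yz^2-2yzw+8yw^2-z^3+z^2w-6zw^2-2w^3=0
\end{multline*}
over $\Q$, with orbit structure $[6,6,6,9]$. According to the computation reported there, $\ev_2$ takes all four values. By Theorem \ref{main}, the closure of its rational points is the whole Brauer--Manin set. In particular, it satisfies weak approximation away from the prime $2$.
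\end{ex}

\end{document}
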